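\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sC}{\mathsf C}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
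\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\QDM}{\mathrm{QDM}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\main}{\mathrm{main}}

\begin{document}

\title[The Floer fundamental cycle of a projective manifold]
{Quantum $D$-modules and the Floer Fundamental Cycle of a Projective Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Givental conjectured that the quantum $D$-module is the $S^1$-equivariant Floer cohomology of the universal cover of the free loop space, and that the $J$-function is the localization of the cycle of loops which bound holomorphic discs. We prove an algebraic form of this conjecture for every smooth complex projective variety. First, we define the Floer fundamental cycle as the closure of the space of holomorphic discs, with its ordinary fundamental class. Its localization is an intrinsic $I$-function. Second, we show that the $D$-module generated by this function is the big quantum $D$-module, after a unique mirror transformation. The small $I$-function equals the small $J$-function for Fano manifolds, and equals Givental's hypergeometric series for toric manifolds. The construction also gives the quantum $D$-module of any projective manifold, after the mirror transformation, a self-dual form over the integers.
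\end{abstract}

\maketitle

\section{Introduction}

Floer theory describes the quantum cohomology of a manifold $X$ as a semi-infinite cohomology of the universal cover of its free loop space. Givental \cite{Giv95} observed that the version which is equivariant under rotation of loops should be a $D$-module, and conjectured that it is the quantum $D$-module. In his picture the unit is the \emph{Floer fundamental cycle}, consisting of the loops which bound holomorphic discs, and the $J$-function arises by localizing this cycle at the constant loops. For projective hypersurfaces he replaced loops by Laurent polynomials and found the hypergeometric series of mirror symmetry.

Vlassopoulos \cite{Vla} and Iritani \cite{Iri06} made this rigorous in toric geometry. Iritani constructed the equivariant Floer cohomology of a toric complete intersection from polynomial loops. He identified it with the quantum $D$-module of the ambient classes by appealing to the mirror theorem \cite{Giv98}, and treated the non-nef case in \cite{Iri08}. There are related models for weighted projective spaces \cite{CCLT} and flag manifolds \cite{Bra}; see also \cite{AK}. The quasimap wall-crossing theorem of Ciocan-Fontanine--Kim \cite{CK14} and Zhou \cite{Zho} covers GIT quotients of affine local complete intersections. All of these models depend on a special presentation of $X$. For general $X$, Coates \cite{Coa} recovered Givental's cone from the virtual class of a graph space and asked how this is related to equivariant Floer theory. The recent lectures \cite{Iri25} still treat the Floer fundamental cycle as a heuristic object. In other directions, Seidel \cite{Sei} studied connections in equivariant Hamiltonian Floer theory, and Budur \cite{Bud} constructed an algebraic loop cohomology for affine varieties.

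Our aim is to carry out Givental's program for an arbitrary smooth complex projective variety $X$. We take his definition literally. Holomorphic discs, unlike spheres, are unobstructed, so their closure in the space of discs with bubbles has an ordinary fundamental class of the right dimension. We give this statement an algebraic meaning and localize the class. The result is a cohomology-valued series $I(\tau)$, where $\tau\in H^*(X)$ is inserted at marked points. It depends only on $X$, and its definition uses neither a virtual class nor a perturbation. The equivariant Floer cohomology $FH(X)$ is the $D$-module generated by $I$.

The main result is Theorem \ref{thm:main}. It says that $FH(X)$ is free on the derivatives $\hbar\partial_\alpha I$, and that there are a unique change of variables $\sigma$ and a unique gauge transformation $Q$, polynomial in $\hbar$, such that
\[
\hbar\partial_\alpha I(\tau)=\sum_\gamma Q_\alpha^\gamma\,
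\hbar(\partial_\gamma J)(\sigma(\tau)).
\]
Thus $FH(X)$ is isomorphic to the pull-back of the big quantum $D$-module, and the closure of the space of discs determines all genus zero Gromov--Witten invariants. There is no assumption on $c_1(X)$, and primitive and odd classes are included. For every Fano manifold we get $I(0)=J(0)$, exactly as Givental predicted (Theorem \ref{thm:nef}). For toric manifolds $I(0)$ is the hypergeometric $I$-function (Theorem \ref{thm:toric}). In that case we recover Iritani's module, and the mirror theorem becomes a consequence of the loop space argument.

The absence of virtual classes has an arithmetic consequence. Intersection numbers of Floer cycles are integers, and so the pulled-back quantum $D$-module and quantum cohomology ring have canonical forms over $\Z$ (Theorem \ref{thm:integral}). Integer-valued invariants without semipositivity were constructed by Bai and Xu \cite{BX}, following Fukaya--Ono and Parker. They need not agree with the usual invariants \cite{BPX}. Our integral product is, over $\Q$, the usual big quantum product at the point $\sigma(0)$.

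The proof compares the closure with the virtual class through a one-parameter family. We thicken the graph space so that only the bubbles remain obstructed. We then weight each component of the intrinsic normal cone of the thickening by $s^r$, where $r$ is the number of nodes of its general curve. The closure is obtained at $s=0$ and the virtual class at $s=1$. The positions of the $r$ nodes define an equivariant cohomology class. It follows that $\hbar\partial_s$ preserves the Floer module, and hence that a change of $s$ can be absorbed into a change of $\tau$.

Several ingredients are borrowed. Polynomiality on graph spaces is due to Givental \cite{Giv96}, and its use to prove freeness to Iritani \cite{Iri06}. The role of Birkhoff factorization comes from \cite{Bar,Gue}. Loops with nilpotent poles were introduced by Kapranov and Vasserot \cite{KV}, and our thickening is a relative of the finite-dimensional models of Grinberg--Kazhdan and Drinfeld \cite{Dri}. Splitting off a main component is familiar from reduced Gromov--Witten invariants in positive genus \cite{VZ,CMMP}.

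Section 2 recalls the quantum $D$-module and graph spaces. Section 3 contains the formal argument which produces mirror transformations. In Section 4 we construct the Floer fundamental cycle and prove the main theorem and the integrality. Section 5 treats manifolds with nef first Chern class and toric manifolds.

We add a word on scope. Iritani's localization map is injective, and what we generalize is its image. We do not construct a chain complex on the loop space, compare with Hamiltonian Floer cohomology, or treat non-projective symplectic manifolds. All series are formal, and torsion in cohomology is ignored.

\section{Graph Spaces and Quantum $D$-modules}

Let $X$ be a connected smooth complex projective variety of dimension $n$. Fix a very ample line bundle $L$ such that $T_X\otimes L$ is globally generated. Put $H=H^*(X,\Q)$, let $H_\Z\subset H$ be the image of integral cohomology, and let $\{\phi_\alpha\}$ be a homogeneous basis of $H_\Z$ with $\phi_0=1$. We write $\tau=\sum\tau^\alpha\phi_\alpha$ and $\partial_\alpha=\partial/\partial\tau^\alpha$. Variables dual to odd classes are odd, and Koszul signs are suppressed.

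For a ring $A$, let $A[\![q,\tau]\!]$ be the ring of formal series in the $\tau^\alpha$ and in $q^\beta$, where $\beta\in H_2(X,\Z)$ is effective. ``Modulo $q$'' means modulo all $q^\beta$ with $\beta\ne0$. Put
\[
\cO^\hbar=\Q[\hbar][\![q,\tau]\!],\qquad
\cH=H\otimes\Q[\hbar,\hbar^{-1}][\![q,\tau]\!],\qquad
(f,g)=\int_X f(\hbar)\cup g(-\hbar).
\]
For $\rho\in H^2(X,\Q)$ let $\theta_\rho$ be the derivation $q^\beta\mapsto(\rho\cdot\beta)q^\beta$. We regard $\cH$ as a $D$-module through the operators
\[
\hbar\partial_\alpha,\qquad P_\rho=\hbar\theta_\rho+\rho\,\cup .
\]
In the loop space picture, $q^\beta$ is a covering transformation and $P_\rho$ is multiplication by the equivariant lift of $\rho$; see \cite[\S4]{Iri06}.

The {\bf quantum $D$-module} $\QDM$ is $H\otimes\cO^\hbar$ with the operators $\hbar\partial_\alpha+\phi_\alpha*_\tau$ and $\hbar\theta_\rho+\rho\,*_\tau$, where $*_\tau$ is the big quantum product, and with the pairing $(\cdot,\cdot)$. The $J$-function is
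\[
J(\tau)=1+\frac{\tau}{\hbar}+\sum_{k,\beta,\alpha}\frac{q^\beta}{k!}
\Big\langle\frac{\phi_\alpha}{\hbar(\hbar-\psi)},\tau,\dots,\tau\Big\rangle_{0,k+1,\beta}\phi^\alpha .
\]
For $f\in\cH$, let $M_f$ be the linear map $\phi_\alpha\mapsto\hbar\partial_\alpha f$. It is known \cite{Giv96,Pan} that $M_J=\id+O(\hbar^{-1})$, that $M_J(1)=J$, and that $M_J\colon\QDM\to\cH$ is an embedding of $D$-modules which preserves the pairings. If $\sigma\in H\otimes\Q[\![q,\tau]\!]$ is even and $\sigma\equiv\tau$ modulo $q$, then $M_J(\sigma)$ likewise embeds the pull-back $\sigma^*\QDM$, whose operators are
\[
\hbar\partial_\alpha+(\partial_\alpha\sigma)*_\sigma,\qquad
\hbar\theta_\rho+(\rho+\theta_\rho\sigma)*_\sigma .
\]
Up to the sign of $\hbar$, Givental's cone is ruled by the spaces $\hbar M_J(\sigma)(H\otimes\cO^\hbar)$ \cite{Giv04}.

Next we recall graph spaces. Let $\zeta$ be the coordinate on $\PP^1$, and let $\C^*$ scale it so that $c_1(T_0\PP^1)=\hbar$. Put
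\[
G_{k,\beta}=\overline M_{0,k}(X\times\PP^1,(\beta,1)).
\]
A point is a {\bf stable graph}. It consists of a marked curve $p\colon C\to\PP^1$, obtained from $\PP^1$ by attaching trees of rational curves, and a map $u\colon C\to X$. Components of the trees are called {\bf bubbles}. Universal curves are denoted by $\pi$, and pull-backs of bundles to $C$ are not indicated.

Let $G^\circ_{k,\beta}$ be the open part with no node or marking over $\infty$. It has an evaluation map $\ev_\infty$ to $X$. Its fixed locus $F_{k,\beta}$ consists of the graphs which are constant on $\PP^1$ and have all special points over $0$. This locus is proper: it is $\overline M_{0,k+1}(X,\beta)$, or $X$ in the two unstable cases.

Chow groups are $\C^*$-equivariant with rational coefficients unless stated otherwise. Push-forward from the fixed locus becomes an isomorphism when $\hbar$ is inverted \cite[Theorem 5.3.5]{Kre}. Following \cite{Bra}, we define $\ev_{\infty*}$ by writing a class as a push-forward from $F_{k,\beta}$ and pushing it from there to $X$. Virtual localization gives \cite[Theorem 1]{Coa}
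\begin{equation}\label{eq:J}
J(\tau)=\sum_{k,\beta}\frac{q^\beta}{k!}\,
\ev_{\infty*}\Big(\prod_{i=1}^k\ev_i^*\tau\cap[G^\circ_{k,\beta}]^{\vir}\Big).
\end{equation}

We shall also use virtual pull-backs. Let $i\colon G\to Y$ be a closed embedding whose normal sheaf is embedded in a vector bundle $E$. Then $i^!$ sends the class of a subvariety $V$ to $0_E^![\sC]$, where $\sC$ is the normal cone of $G\cap V$ in $V$. This operation commutes with proper push-forward and with Gysin maps, and it is functorial for compatible obstruction theories \cite[\S4]{Man}.

\section{Polynomial Families of $I$-functions}

This section is purely formal. We fix an integer $d$, work modulo the $q^\beta$ with $L\cdot\beta>d$, and introduce a parameter $s$. Put $\cO^\hbar_s=\Q[s,\hbar][\![q,\tau]\!]$.

\begin{definition}
A series $I_s\in H\otimes\Q[s,\hbar,\hbar^{-1}][\![q,\tau]\!]$ is a {\bf polynomial family} if $I_s\equiv e^{\tau/\hbar}$ modulo $q$ and
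\[
(\Theta I_s,\ \hbar\partial_\gamma I_s)\in\cO^\hbar_s
\]
for every $\gamma$ and every monomial $\Theta$, including $\Theta=1$, in the operators $\hbar s\partial_s$ and $\hbar\partial_\alpha$.
\end{definition}

\begin{proposition}\label{prop:free}
Let $I_s$ be a polynomial family and put $e_\alpha=\hbar\partial_\alpha I_s$. The $\cO^\hbar_s$-module $\mathcal F$ spanned by the $e_\alpha$ is free on them. It contains $I_s$ and is preserved by $\hbar\partial_\alpha$ and $\hbar\partial_s$.
\end{proposition}

\begin{proof}
Since $e_\alpha\equiv\phi_\alpha e^{\tau/\hbar}$ modulo $q$, the $e_\alpha$ form a basis over $\Q[s,\hbar,\hbar^{-1}][\![q,\tau]\!]$. Their Gram matrix has entries in $\cO^\hbar_s$ and reduces modulo $q$ to that of the Poincar\'e pairing. It is therefore invertible over $\cO^\hbar_s$. Hence a series $f$ lies in $\mathcal F$ if and only if $(f,e_\gamma)\in\cO^\hbar_s$ for all $\gamma$. This shows that all $\Theta I_s$ lie in $\mathcal F$. It also shows that $sf\in\mathcal F$ implies $f\in\mathcal F$, so that $\hbar\partial_se_\alpha\in\mathcal F$.
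\end{proof}

\begin{theorem}\label{thm:rigid}
Let $I_s$ be a polynomial family with $I_1=J$. There are unique $\sigma\in H\otimes\Q[\![q,\tau]\!]$ and $Q\in\End(H)\otimes\cO^\hbar$, congruent to $\tau$ and $\id$ modulo $q$, such that
\[
M_{I_0}(\tau)=M_J(\sigma)\circ Q .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:free} we can write $\hbar\partial_sI_s=\sum c^\alpha e_\alpha$ with $c^\alpha\in\cO^\hbar_s$. The $c^\alpha$ vanish modulo $q$. Put $c_0^\alpha=c^\alpha|_{\hbar=0}$ and $V=\partial_s-\sum c_0^\alpha\partial_\alpha$. Then
\[
VI_s=\sum_\alpha\frac{c^\alpha-c_0^\alpha}{\hbar}\,e_\alpha\in\mathcal F,
\qquad
Ve_\gamma=\hbar\partial_\gamma(VI_s)+\sum_\alpha(\partial_\gamma c_0^\alpha)e_\alpha\in\mathcal F .
\]
Thus $VM_{I_s}=M_{I_s}\circ\Omega$ for a matrix $\Omega$ over $\cO^\hbar_s$ which vanishes modulo $q$.

Solve the equations
\[
\frac{d\tau^\alpha(s)}{ds}=-c_0^\alpha(s,\tau(s)),\quad\tau(0)=\tau,
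\qquad
\frac{dU}{ds}=U\circ\Omega(s,\tau(s)),\quad U(0)=\id .
\]
The right hand sides vanish modulo $q$. Hence Picard iteration terminates, and each coefficient of the solutions is a polynomial in $s$. The matrices $M_{I_s}(\tau(s))$ and $M_{I_0}(\tau)\circ U(s)$ satisfy the same differential equation and agree at $s=0$, so they are equal. Take $\sigma=\tau(1)$ and $Q=U(1)^{-1}$.

If $(\sigma',Q')$ is another solution, then $M_J(\sigma')^{-1}M_J(\sigma)=Q'Q^{-1}$. The left side is $\id+O(\hbar^{-1})$ and the right side is polynomial in $\hbar$, so both are the identity. The coefficient of $\hbar^{-1}$ in $J(\sigma)=J(\sigma')$ gives $\sigma=\sigma'$.
\end{proof}

\section{Equivariant Floer Theory for Projective Manifolds}

\subsection{The Floer Fundamental Cycle}

We begin with the picture behind the definition. Let $\cL_+$ and $\cL_-$ be the sets of loops which bound holomorphic discs centered at $0$ and at $\infty$. Maps $\PP^1\to X$ of class $\beta$ form the intersection of $\cL_+$ with a translate of $\cL_-$. To localize $\cL_+$ at the $\beta$-th copy of $X$, one takes this intersection and applies $\ev_{\infty*}$. Only a formal neighborhood of $\cL_-$ matters. In local coordinates a loop in this neighborhood is a series $\sum a_\nu\zeta^\nu$ with $a_\nu$ nilpotent for $\nu>0$, and $\cL_-$ is defined by the vanishing of these coefficients. We obtain finite-dimensional spaces by allowing only the modes $\nu\le m$.

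We need a family of local coordinates. Embed $X$ in a projective space by $L$. Let $X'$ parametrize a point $x\in X$, a hyperplane not containing $x$, and a linear projection of its complement, with origin $x$, onto $T_xX$. Then $X'\to X$ is a tower of affine bundles. Each $x'\in X'$ gives a map $\kappa_{x'}$ from a neighborhood of $x$ to $T_xX$. Choose an open neighborhood $U\subset X'\times X$ of the graph of $X'\to X$ on which these maps are \'etale and vanish only at $x$. Any other family of coordinates over a tower of affine bundles would do as well.

For a curve $C$ with no special point over $\infty$, put $C^\circ=C\setminus p^{-1}(\infty)$. A {\bf stable disc} over a scheme $S$ of finite type consists of a family of such curves, a map $x'\colon S\to X'$ and a map $u\colon C^\circ\to X$, subject to two conditions.
\begin{enumerate}
\item Over $S_{\rm red}$, the map $u$ extends to a family in $G^\circ_{k,\beta}$ with $u(\infty)=x$.
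\item The Laurent expansion $\kappa_{x'}\circ u=\sum a_\nu\zeta^\nu$ at $\infty$ has $a_0=0$ and $a_\nu=0$ for $\nu>m$.
\end{enumerate}
Let $\cD^m_{k,\beta}$ be the stack of stable discs.

\begin{lemma}
The stack $\cD^m_{k,\beta}$ is a Noetherian formal Deligne--Mumford stack with a $\C^*$-action. The polar part $w=\sum_{\nu=1}^ma_\nu\zeta^\nu$ is an equivariant section of $W=\bigoplus_{\nu=1}^mT_xX\otimes\zeta^\nu$. It generates an ideal of definition, and its zero locus is $G'=G^\circ_{k,\beta}\times_XX'$.
\end{lemma}

\begin{proof}
Prescribe $(x',w)$ over an infinitesimal neighborhood $S$ of the zero section of $W\to X'$. Since $\kappa$ is \'etale and $w$ is nilpotent, translation by $w$ lifts uniquely to an automorphism of $U_S\times\C^*$. Use it to glue $X\times S\times\A^1$ to $U_S\times(\PP^1\setminus0)$. We obtain a smooth separated scheme over $S\times\PP^1$, whose sections over $C$ are the maps $u$ with polar part $w$. Such sections form an algebraic stack locally of finite type. Stability and the class $\beta$ are open conditions, and $a_0=0$ is closed. For $w=0$ we obtain $G'$.
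\end{proof}

Suppose that a stack, possibly formal, carries a family of curves as above. Locally let $f$ be the product of the smoothing parameters $f_y$ of the nodes $y$. The {\bf main part} of the stack is defined by the ideal of functions killed by a power of $f$. It is the schematic closure of the locus without bubbles, and it commutes with flat base change.

\begin{definition}\label{def:floer}
The {\bf Floer fundamental cycle} is the system of main parts of the $\cD^m_{k,\beta}$, for $m\ge L\cdot\beta$. Let $\sC_\cD\subset W|_{G'}$ be the normal cone of $\{w=0\}$ in the main part. Let $\Delta_{k,\beta}\in A_*(G^\circ_{k,\beta})$ be the class whose pull-back to $G'$ is the intersection product $0_W^![\sC_\cD]$. The {\bf $I$-function} of $X$ is
\[
I(\tau)=\sum_{k,\beta}\frac{q^\beta}{k!}\,
\ev_{\infty*}\Big(\prod_{i=1}^k\ev_i^*\tau\cap\Delta_{k,\beta}\Big)\in\cH .
\]
The {\bf equivariant Floer cohomology} $FH(X)$ is the smallest $\cO^\hbar$-submodule of $\cH$ which contains $I$ and is preserved by all $\hbar\partial_\alpha$ and $P_\rho$.
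\end{definition}

Proposition \ref{prop:compare} will show that $\Delta_{k,\beta}$ has dimension $n+c_1\cdot\beta+k$ and does not depend on $m$ or on the coordinates. The element $\hbar\partial_\alpha I(0)$ is the localization of the cycle of discs whose center lies on a cycle dual to $\phi_\alpha$.

\begin{lemma}\label{lem:divisor}
We have $\hbar\partial_0I=I$ and $\hbar\partial_\rho I=P_\rho I$ for $\rho\in H^2(X,\Q)$.
\end{lemma}

\begin{proof}
Forgetting the last marking identifies $\cD^m_{k+1,\beta}$ with the universal curve $C^\circ$ over $\cD^m_{k,\beta}$. This is flat. The additional boundary components are the marked sections, which are relative Cartier divisors. So the main parts correspond, and $\Delta_{k+1,\beta}$ is the flat pull-back of $\Delta_{k,\beta}$. Over $F_{k,\beta}$ the fiber is $\A^1$ with a possibly empty tree at $0$. The localized integrals of $1$ and $u^*\rho$ over it are $1/\hbar$ and $\rho/\hbar+\rho\cdot\beta$.
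\end{proof}

\subsection{A Global Model}

The spaces $\cD^m$ exist only over $G^\circ$. To pair two Floer cycles we need a model which extends over the proper space $G$, and also over a degeneration of $\PP^1$.

Let $\Sigma\to B$ be either $\PP^1$ over a point, or the family of conics
\[
\Sigma=\{\zeta_0\zeta_1=\epsilon\zeta_2^2\}\subset\PP^2\times\A^1\longrightarrow B=\A^1 .
\]
In the second case $\C^*$ scales $\zeta=\zeta_2/\zeta_0$ and fixes $\epsilon$. The central fiber is the union of a line $\Sigma^+$ through $0=[1:0:0]$ and a line $\Sigma^-$ through $\infty=[0:1:0]$. The involution $\zeta_0\leftrightarrow\zeta_1$ exchanges these lines and inverts the action.

Let $\fM$ be the stack of $k$-pointed curves $p\colon C\to\Sigma_\epsilon$ obtained from a fiber by attaching trees at smooth points. The singular point of $\Sigma_0$ is never counted as a node. We equip the components with nonnegative integer weights, which add up when a node is smoothed; this is an \'etale base change \cite{Cos}. The stack $\fM$ is smooth over $B$, and the total space $\cC$ of its universal curve is smooth. Let $G\to\fM$ be the stack of stable graphs $u\colon C\to X$ of class $\beta$, weighted by the degrees of $L$.

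For a node $y$, let $d_y$ be the total weight of the part of the tree beyond $y$. Locally on $\fM$ this part sweeps out a divisor $\cC_y\subset\cC$, lying over $\{f_y=0\}$. The sums
\[
Z=\sum_yd_y\,\cC_y
\]
glue to an effective Cartier divisor on $\cC$. The bundle $\cO(\cC_y)$ has degree $1$ on the component just before $y$, degree $-1$ on the component just beyond $y$, and degree $0$ elsewhere. So the degree of $\cO(-Z)$ on a bubble is its weight. On a component of $\Sigma_\epsilon$ it is minus the total weight of the attached trees.

Fix $d\ge1$ and consider only classes with $L\cdot\beta\le d$. Choose an equivariant map from $\Sigma$ to a projective space, of degree at least $d$ on every component of every fiber. For the conics we take the $d$-th Veronese map of $\PP^2$, and for $\Sigma_1$ and $\Sigma^\pm$ we take its restrictions. The Segre product with the embedding of $X$ by $L$ is a map $j\colon X\times\Sigma\to\bP$ to a projective space. It embeds $X\times\cC$ in $\bP\times\cC$. Let $N$ be the normal bundle.

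From now on $C^\circ$ may denote the preimage of any affine open subset of the smooth locus of $\Sigma_\epsilon$ which contains the images of all nodes and markings.

\begin{lemma}\label{lem:vanish}
Let $(C,u)$ be a point of $G$.
\begin{enumerate}
\item The bundles $T_\bP(-Z)$ and $N(-Z)$ on $C$ are globally generated and have no $H^1$.
\item We have $H^1(C^\circ,T_X(-Z))=0$. If $\Sigma=\PP^1$ and $(C,u)\in G^\circ$, then $H^1(C,T_X(-Z+m\infty))=0$ for $m\ge L\cdot\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A line bundle of nonnegative degree on each component of a nodal curve of genus zero is globally generated and has no $H^1$. The bundles in (1) are quotients of sums of copies of $\cO_\bP(1)(-Z)$, which is such a line bundle. The bundle $T_X(-Z)$ is a quotient of a sum of copies of $L^{-1}(-Z)$. This line bundle has degree zero on every bubble, so it is pulled back from $\Sigma_\epsilon$. Its total degree is $-L\cdot\beta$. Since $Rp_*\cO_C=\cO$, part (2) follows.
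\end{proof}

We use the following construction. Take a smooth family over $\cC$ and a smooth closed subfamily with ideal $\mathcal I$, and let $z$ be a local equation of $Z$. The {\bf dilatation} along the subfamily is $\Spec\cO[\mathcal I/z]$. If $(x,y)$ are \'etale fiber coordinates in which the subfamily is $y=0$, then $(x,y/z)$ are \'etale fiber coordinates on the dilatation. So the dilatation is smooth over $\cC$. Over $\cC\setminus Z$ nothing is changed.

Let $\cV$ be the dilatation of $\bP\times\cC$ along $X\times\cC$. It contains $X\times\cC$ as the subfamily $y/z=0$, with normal bundle $N(-Z)$. We write $T_\cV$ for its tangent bundle over $\cC$. Let
\[
Y=\{(C,v)\mid C\in\fM,\ v\text{ is a section of }\cV\text{ over }C\}.
\]
Roughly, $v$ is a map to $\bP$ which is required to lie in $X$ only along $Z$. The stack $G$ is locally closed in $Y$. We replace $Y$ by an invariant open Deligne--Mumford substack of finite type in which $i\colon G\to Y$ is closed, and we shrink it further when convenient.

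The stacks $G$ and $Y$ have the usual perfect obstruction theories over $\fM$, dual to $R\pi_*T_X$ and $R\pi_*T_\cV$ \cite{BF}. By Lemma \ref{lem:vanish},
\[
K=\pi_*T_\bP(-Z),\qquad E=\pi_*N(-Z)
\]
are vector bundles on $G$, and $R\pi_*T_X(-Z)=[K\to E]$. The exact sequence $0\to T_X\to T_\cV\to N(-Z)\to0$ along $X\times\cC$ gives a compatible obstruction theory for $i$ with bundle $E$. Hence
\begin{equation}\label{eq:vir}
i^![Y]^\vir=[G]^\vir .
\end{equation}
Where there are no bubbles, $Y$ parametrizes maps from $\Sigma_\epsilon$ to $\bP$ and is unobstructed. Let $Y^\main$ be the closure of this locus, and let $\sC_Y\subset E$ be the normal cone of $G\cap Y^\main$ in $Y^\main$.

\subsection{Comparison of the Two Models}

Let $\cV'$ be the dilatation of $\bP\times X\times\cC$ along the graph of $j$. Let $\tilde x$ be the coordinates $x$ on the factor $X$. Then $\cV'$ has coordinates $(\tilde x,(x-\tilde x)/z,y/z)$, or equally $(x,(x-\tilde x)/z,y/z)$. So the two projections
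\[
\cV\longleftarrow\cV'\longrightarrow X\times\cC
\]
are smooth. Along the diagonal copy of $X\times\cC$ their relative tangent bundles are $T_X(-Z)$ and $T_\bP(-Z)$ respectively.

A {\bf matched pair} consists of a section $v$ of $\cV$ over $C$, a map $u\colon C^\circ\to X$, and a lift of $(v,u)$ to $\cV'$ over $C^\circ$. Informally, $u\equiv v$ modulo $Z$. A stable graph gives a matched pair with $v=u$.

\begin{lemma}\label{lem:match}
Consider an infinitesimal deformation of the matched pair of a point of $G$, and an extension of its curve to a larger Artinian base.
\begin{enumerate}
\item Every extension of $v$ is part of an extension of the matched pair.
\item Every extension of $u$ is part of an extension of the matched pair.
\end{enumerate}
The first order deformations which fix $C$ and $v$ form $H^0(C^\circ,T_X(-Z))$. Those which fix $C$ and $u$ form $H^0(C,T_\bP(-Z))$.
\end{lemma}

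\begin{proof}
Given $v$, a matched pair is a section of the smooth scheme $v^*\cV'$ over $C^\circ$. Given $u$, the smooth scheme $u^*\cV'$ over $C^\circ$ is a product with $\bP$ away from $Z$. It therefore extends to a smooth scheme over all of $C$, and a matched pair is a section of this extension. The obstructions lie in $H^1(C^\circ,T_X(-Z))$ and $H^1(C,T_\bP(-Z))$, which vanish by Lemma \ref{lem:vanish}.
\end{proof}

Now let $\Sigma=\PP^1$. For use in Section 5 we isolate the properties of $\cD^m$ that matter. An {\bf approximation} is a Noetherian formal Deligne--Mumford stack $\cD$ with the following equivariant data: a family of curves with a map $u\colon C^\circ\to X$, where $C^\circ=C\setminus p^{-1}(\infty)$, and a section of a vector bundle $W$ which generates an ideal of definition. We require the zero locus $G'$ to be a tower of affine bundles over $G^\circ$, carrying the pull-back of the universal family. The weights extend uniquely from $G'$ to $\cD$.

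Let $\cE$ be the stack of matched pairs over $\cD$, completed along the copy of $G'$ where $v=u$. By Lemma \ref{lem:match}, $\cE\to\cD$ is formally smooth with relative tangent bundle $K$. We call $\cD$ {\bf transversal} if $\cE\to Y$ is formally smooth and
\begin{equation}\label{eq:trans}
T_{\cE/Y}=T_{G'/G^\circ}+W+R\pi_*T_X(-Z)
\end{equation}
in the equivariant $K$-group of $G'$.

\begin{proposition}\label{prop:compare}
For a transversal approximation, $0_W^![\sC_\cD]$ is the pull-back of $i^![Y^\main]$ to $G'$. The approximation $\cD^m_{k,\beta}$ is transversal for $m\ge L\cdot\beta$. In particular,
\[
\Delta_{k,\beta}=i^![Y^\main]\big|_{G^\circ_{k,\beta}} .
\]
\end{proposition}

\begin{proof}
The maps $\cD\leftarrow\cE\to Y$ are formally smooth, hence flat. So $\cE^\main$ is the preimage of both main parts. Let $\sC_\cE$ be the normal cone of $G'\cap\cE^\main$ in $\cE^\main$, and put $K'=T_{\cE/Y}/T_{G'/G^\circ}$. The two maps restrict to the smooth maps $G'\leftarrow G'\to G^\circ$. On complete local rings, each is therefore a projection with fiber $\A^a\times\A^b$, in which $G'$ is the product of its image with $\A^a\times0$. This gives exact sequences of cones
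\begin{equation}\label{eq:cones}
0\to K\to\sC_\cE\to\sC_\cD\to0,\qquad
0\to K'\to\sC_\cE\to\sC_Y|_{G'}\to0 .
\end{equation}
In particular these cones are pure-dimensional. By \cite[Example 4.1.6]{Ful} their Segre classes satisfy
\[
s(\sC_\cD)=c(K)\cap s(\sC_\cE),\qquad s(\sC_Y|_{G'})=c(K')\cap s(\sC_\cE).
\]
Condition \eqref{eq:trans} says that $W+K=E+K'$. Hence $c(W)\cap s(\sC_\cD)=c(E)\cap s(\sC_Y|_{G'})$. The terms of the expected dimension are the two intersection products \cite[Proposition 6.1]{Ful}.

Now take $\cD=\cD^m$. Consider a point of $\cE$ over an Artinian ring, and a lift of $(C,v)$ along a small extension with kernel $\mathfrak a$. Lift $x'$ arbitrarily, and lift $u$ by Lemma \ref{lem:match}(1). The coefficients $a_0$ and $a_\nu$ for $\nu>m$ then lie in $\mathfrak a$. Since $H^1(C,T_X(-Z+m\infty))=0$, we can remove those with $\nu>m$ by changing the lift by an element of $H^0(C^\circ,T_X(-Z))\otimes\mathfrak a$. We then remove $a_0$ by moving $x'$, which does not affect the polar part. So $\cE\to Y$ is formally smooth.

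The same computation shows that $T_{\cE/Y}$ is an extension of $\pi_*T_X(-Z+m\infty)$ by $T_{X'/X}$. The bundle of polar parts $\pi_*(T_X(m\infty)|_{m\infty})$ has a filtration whose graded bundle is $W$. This proves \eqref{eq:trans}.
\end{proof}

\subsection{Interpolation and the Pairing}

We return to general $\Sigma$. Let $\fc$ be the intrinsic normal cone of $Y$ over $\fM$, embedded in the vector bundle stack $\mathfrak E$ of the obstruction theory. Let $[\fc]_r$ be the sum, with multiplicities, of those components whose generic point lies over a curve with exactly $r$ nodes.

For a stack over $\fM$, a superscript $(r)$ denotes the stack, finite over it, which parametrizes in addition a set of $r$ nodes. Each component of $[\fc]_r$ has a unique birational lift to $\mathfrak E^{(r)}$. Intersecting the lifted cycle with the zero section, we obtain
\[
[Y]_r\in A_*(Y^{(r)}),\qquad [G]_r:=i^![Y]_r\in A_*(G^{(r)}).
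\]
By \eqref{eq:vir}, the push-forwards of the $[G]_r$ add up to $[G]^\vir$. Over the locus without bubbles we have $\fc=\mathfrak E$. Hence $[\fc]_0$ is the class of $\mathfrak E|_{Y^\main}$, and $[Y]_0=[Y^\main]$. If $\beta=0$, then $Z=0$ and $Y$ is unobstructed, so only $r=0$ occurs.

Identify $\Sigma^+$ with $\PP^1$, so that the singular point of $\Sigma_0$ becomes $\infty$. Let $G^\pm\subset Y^\pm$ be the spaces for $\Sigma^\pm$, restricted to curves with no special point there. Thus $G^+=G^\circ$. Modulo the $q^\beta$ with $L\cdot\beta>d$, define
\[
I_s(\tau)=\sum_{k,\beta,r}\frac{q^\beta s^r}{k!}\,
\ev_{\infty*}\Big(\prod_{i=1}^k\ev_i^*\tau\cap[G^+_{k,\beta}]_r\Big).
\]
By Proposition \ref{prop:compare} and \eqref{eq:J},
\begin{equation}\label{eq:ends}
I_0=I,\qquad I_1=J,\qquad I_s\equiv e^{\tau/\hbar}\pmod q .
\end{equation}
By symmetry, the corresponding series for $\Sigma^-$ is $I_s$ with $\hbar$ replaced by $-\hbar$.

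The decomposition of a cone into components does not in general commute with base change. The purpose of passing from $G$ to $Y$ is the next lemma, which ensures that here it does. Call a map from $Y$ to a smooth variety $S$ {\bf locally trivial} if the complete local ring $R$ of $Y$ at each closed point of $G$ has the form $R_0[\![t_1,\dots,t_e]\!]$, where the $t_i$ are local coordinates of $S$ and $R_0$ contains smoothing parameters $f_y$ of all the nodes.

\begin{lemma}\label{lem:trivial}
For the family of conics, the map $Y\to B$ is locally trivial. The evaluation maps $Y^\pm\to\bP$ at the singular point of $\Sigma_0$ are locally trivial.
\end{lemma}

\begin{proof}
We use Zariski's lemma: if $\delta$ is a derivation of a complete Noetherian local $\Q$-algebra $R$, and $\delta t=1$ for an element $t$ of the maximal ideal, then $R=(\ker\delta)[\![t]\!]$.

Take a point of $G$ over $b\in B$ and choose $C^\circ$. Its image in $\Sigma_b$ is smooth and affine, so the formal deformation of this image over $B$ is trivial. A trivialization identifies the formal germ of $\fM$ with that of $\fM_b\times B$, in such a way that $C^\circ$ and the $f_y$ come from the first factor.

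By Lemma \ref{lem:match}(1), complete the universal section $v$ over $R$ to a formal matched pair $(v,u)$. Over $R[\eta]/(\eta^2)$, take the curve with the same component in $\fM_b$ and with $\epsilon$ replaced by $\epsilon+\eta$. Its open part $C^\circ$ is the constant extension, so we may extend $u$ constantly. By Lemma \ref{lem:match}(2), $v$ extends as well. The resulting homomorphism $R\to R[\eta]/(\eta^2)$ defines a derivation $\delta$ with $\delta\epsilon=1$ and $\delta f_y=0$. Zariski's lemma proves the first claim.

For the second, sections of $\pi_*T_\cV$ are vector fields on $Y^\pm$ over $\fM$. The natural map $T_\bP(-Z)\to T_\cV$ is an isomorphism away from $Z$. By Lemma \ref{lem:vanish}(1), the coordinate vector fields $\partial/\partial t_i$ of $\bP$ therefore lift to derivations $\delta_i$ of $R$ which kill the $f_y$. Apply Zariski's lemma to $\delta_1$. The other $\delta_i$ induce derivations of $R/(t_1)\cong\ker\delta_1$, and we continue by induction.
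\end{proof}

For the family of conics, the fiber of $G$ over $\epsilon=1$ is the graph space $G_{k,\beta}$. The fiber over $\epsilon=0$ is the disjoint union of the $G^+\times_XG^-$, over all distributions of the markings and of $\beta$. Let $\delta_X$ and $\delta_\bP$ denote diagonal embeddings.

\begin{proposition}\label{prop:split}
The Gysin restriction of $[G]_r$ to $\epsilon=1$ is $[G_{k,\beta}]_r$. Its restriction to $G^+\times_XG^-$ is
\[
\sum_{r_++r_-=r}\delta_X^!\big([G^+]_{r_+}\times[G^-]_{r_-}\big).
\]
\end{proposition}

\begin{proof}
Suppose that $Y\to S$ is locally trivial, and that $\fc$ is formed relative to a stack smooth over $S$. Embed $\Spec R_0$ in the spectrum of a power series ring. The product of its normal cone with the germ of $S$ computes $\fc$, up to vector bundles. So $\fc$ is formally a product with $S$, compatibly with the equations of the nodes. For a smooth subvariety $S'\subset S$, it follows that near $G$ the cone $\fc|_{S'}$ is the intrinsic normal cone of $Y|_{S'}$. It also follows that the lift of $[\fc]_r$ meets the preimage of $S'$ properly, in the corresponding cycle for $Y|_{S'}$. Hence $[Y]_r$ restricts to $[Y|_{S'}]_r$.

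By Lemma \ref{lem:trivial} this applies to $Y\to B$. Since $i^!$ commutes with Gysin maps, we get the first claim. We also see that the restriction to $\epsilon=0$ is $i_0^![Y_0]_r$, where $i_0$ embeds $G^+\times_XG^-$ in $Y_0=Y^+\times_\bP Y^-$.

We may compute $[Y^\pm]_r$ relative to $\fM\times\bP$, using sections of $T_\cV$ which vanish at the singular point. This replaces $\mathfrak E$ by a $T_\bP$-torsor over it and $\fc$ by its preimage \cite{KKP}, so the classes do not change. The same holds for $Y_0$, whose obstruction theory then becomes the direct sum of those of $Y^\pm$. The cone of a product is the product of the cones, and numbers of nodes add. Applying the first paragraph to $Y^+\times Y^-\to\bP\times\bP$, we find
\[
[Y_0]_r=\sum_{r_++r_-=r}\delta_\bP^!\big([Y^+]_{r_+}\times[Y^-]_{r_-}\big).
\]

It remains to check that $i_0^!\,\delta_\bP^!=\delta_X^!\,(i^+\times i^-)^!$. For each of $Y^+$, $Y^-$ and $Y_0$, evaluation at the singular point gives a surjection $E\to N$. By functoriality, $i^!$ is the Gysin map of $X\subset\bP$ followed by a virtual pull-back with bundle $\ker(E\to N)$. For $Y_0$ this second operation is the base change by $\delta_X$ of the product of those for $Y^\pm$, and so it commutes with $\delta_X^!$. The identity now follows from the equality of the composites $X\to\bP\to\bP\times\bP$ and $X\to X\times X\to\bP\times\bP$.
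\end{proof}

Let $[0]$ and $[\infty]$ be the equivariant classes of the fixed points of $\PP^1$, and let $\ev_i$ now take values in $X\times\PP^1$. The images of the $r$ chosen nodes define a map $G_{k,\beta}^{(r)}\to\operatorname{Sym}^r\PP^1=\PP^r$. Let $h$ be the pull-back of the class of the hyperplane of divisors containing $0$, with $h=0$ if $r=0$.

\begin{proposition}[polynomiality]\label{prop:poly}
We have
\begin{multline}\label{eq:pairing}
\Big((\hbar s\partial_s)^c\prod_{i=1}^a(\hbar\partial_{\alpha_i})I_s,\
\prod_{i=1}^b(\hbar\partial_{\gamma_i})I_s\Big)\\
=\sum_{k,\beta,r}\frac{q^\beta s^r}{k!}\int_{[G_{k+a+b,\beta}]_r}
h^c\prod_{i=1}^k\ev_i^*\tau
\prod_{i=1}^a\ev_{k+i}^*(\phi_{\alpha_i}[0])
\prod_{i=1}^b\ev_{k+a+i}^*(\phi_{\gamma_i}[\infty]).
\end{multline}
In particular, $I_s$ is a polynomial family.
\end{proposition}

\begin{proof}
For the family of conics, the fixed locus of $G^{(r)}$ is $F\times B$. Here $F$ is the disjoint union of the fiber products over $X$ of the fixed loci of $(G^+)^{(r_+)}$ and $(G^-)^{(r_-)}$. After inverting $\hbar$, write $[G]_r$ as the push-forward of a class on $F\times B$. By homotopy invariance its restrictions to $\epsilon=1$ and $\epsilon=0$ are the same class on $F$. By Proposition \ref{prop:split}, the localization of the class on the graph space is thus $\delta_X^!$ of the product of the localizations of $[G^+]_{r_+}$ and $[G^-]_{r_-}$.

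On such a component $h$ restricts to $r_+\hbar$. A marking with insertion $\phi[0]$ contributes only if it lies over $0$, and then gives $\hbar\phi$. A marking with insertion $\phi[\infty]$ contributes only over $\infty$, and gives $-\hbar\phi$. Summing over the distributions of the other markings, of $\beta$ and of $r$, we obtain \eqref{eq:pairing}. Its right hand side consists of equivariant integrals over proper stacks, so it has no negative powers of $\hbar$.
\end{proof}

\subsection{Floer Cohomology and the Quantum $D$-module}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex projective variety.
\begin{enumerate}
\item The equivariant Floer cohomology $FH(X)$ is a free $\cO^\hbar$-module with basis $\hbar\partial_\alpha I$.
\item There are unique $\sigma\in H\otimes\Q[\![q,\tau]\!]$ and $Q\in\End(H)\otimes\cO^\hbar$, congruent to $\tau$ and $\id$ modulo $q$, such that $M_I(\tau)=M_J(\sigma)\circ Q$.
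\item The map $\hbar\partial_\alpha I\mapsto Q(\phi_\alpha)$ is an isomorphism of $D$-modules
\[
FH(X)\cong\sigma^*\QDM
\]
which preserves the pairings.
\end{enumerate}
In particular, $\hbar I$ lies on Givental's cone, and $I$ determines the big $J$-function.
\end{theorem}

\begin{proof}
Fix $d$. By Proposition \ref{prop:poly} and \eqref{eq:ends}, the results of Section 3 apply to $I_s$. Proposition \ref{prop:free} at $s=0$ shows that the span of the $\hbar\partial_\alpha I$ is free, contains $I$ and is preserved by the $\hbar\partial_\alpha$, up to degree $d$. Since $d$ is arbitrary, this holds without truncation. The span is preserved by $P_\rho$ by Lemma \ref{lem:divisor}. This proves (1).

Theorem \ref{thm:rigid} gives $(\sigma,Q)$ up to degree $d$. By uniqueness these pairs are compatible as $d$ grows, which proves (2). Since $Q$ is invertible over $\cO^\hbar$, the module $FH(X)$ is the image of $M_J(\sigma)$. This is (3). Finally, $I=M_J(\sigma)Q(1)$ by Lemma \ref{lem:divisor}. The Birkhoff factorization of $M_I$ recovers $J(\sigma)$, hence the invertible change of variables $\sigma$, and hence $J$.
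\end{proof}

\subsection{Integrality}

Graph spaces are stacks, so a class constructed from fundamental classes could still have denominators. For the Floer fundamental cycle they cancel.

\begin{proposition}\label{prop:integral}
The push-forward of $[G_{k,\beta}]_0$ to $(X\times\PP^1)^k$ comes from the equivariant Chow group with integer coefficients.
\end{proposition}

\begin{proof}
We have $[G]_0=0_E^![\sC_Y]$. Let $\sC_1$ be a component of $\sC_Y$, let $\mu$ be its multiplicity, and let $G_1\subset G$ be its support, with generic stabilizer $\Gamma$. We show that $|\Gamma|\cdot0_E^![\sC_1]$ has integral push-forward, and that $|\Gamma|$ divides $\mu$. Near a given point of $G$, any point of $\PP^1$ lying under no special point can play the role of $\infty$. So we may use the sequences \eqref{eq:cones} for $\cD^m$ locally, disregarding the $\C^*$-action.

Put $\Ob=\operatorname{Coker}(K\to E)=R^1\pi_*T_X(-Z)$. By Lemma \ref{lem:vanish}(2), each fiber of $\Ob$ is a quotient of $H^0(T_X(m\infty)|_{m\infty})$. Automorphisms of a stable graph are the identity on the component $\PP^1$, so they act trivially on these fibers.

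The cone $\sC_\cE$ is invariant under $K$ and surjects onto $\sC_Y|_{G'}$. The composite $K\to\sC_\cE\to E$ takes a deformation of $v$ to its normal component, so it is the natural map. Hence $\sC_Y$, and therefore $\sC_1$, is invariant under the image of $K\to E$.

Choose an equivariant blow-up $\widetilde G_1\to G_1$ on which $\Ob$ modulo torsion becomes a vector bundle $\overline E$. By the invariance, $\sC_1$ is birational to the preimage of an integral cone $\overline\sC\subset\overline E$. So $0_E^![\sC_1]$ is the push-forward of $0^!_{\overline E}[\overline\sC]$. Stabilizers act trivially on $\overline E$, so $\overline E$ descends to the coarse space of $\widetilde G_1$. The cone $\overline\sC$ has generic stabilizer $\Gamma$, and its class pushes forward to $1/|\Gamma|$ times the class of its coarse space. This proves the first assertion.

For the second, \eqref{eq:cones} shows that $\mu$ is the multiplicity of a component of $\sC_\cD$ supported over $G_1$. Let $A$ be the complete local ring of $(\cD^m)^\main$ at a general point of this support. The group $\Gamma$ acts on $A$, and the action on $\Spec A[1/f]$ is free. Indeed, suppose that an element acts trivially on $A/\mathfrak p$ for a prime $\mathfrak p$ not containing $f$. It gives an automorphism over $\PP^1$ of the family of curves over $A/\mathfrak p$. The generic fiber is $\PP^1$, so this automorphism is the identity, also on the closed fiber.

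Let $\mathfrak b\subset A$ be the ideal of $\{w=0\}$. The normal cone is the divisor $t=0$ in the spectrum of the extended Rees algebra $A[t,\mathfrak bt^{-1}]$. Let $O$ be the local ring of this algebra at a generic point of our component. It has dimension one, and $\mu$ is the length of $O/tO$. The group $\Gamma$ acts trivially on the germ of the support and on $W$. Therefore it acts on $O$, and trivially on the residue field. The ring $O$ is finite over $O^\Gamma$ and has the same residue field. By freeness it has rank $|\Gamma|$ at each minimal prime of $O^\Gamma$. Since $t\in O^\Gamma$ is a nonzerodivisor, \cite[Lemma A.2.7]{Ful} gives
\[
\mu=\operatorname{length}_{O^\Gamma}(O/tO)
=|\Gamma|\cdot\operatorname{length}(O^\Gamma/tO^\Gamma).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:integral}
Let $FH_\Z$ be the $\Z[\hbar][\![q]\!]$-span of the $\hbar\partial_\alpha I(0)$.
\begin{enumerate}
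\item The pairing on $FH_\Z$ takes values in $\Z[\hbar][\![q]\!]$ and is unimodular.
\item The module $FH_\Z$ contains all $\hbar\partial_{\alpha_1}\cdots\hbar\partial_{\alpha_a}I(0)$, and it is preserved by $P_\rho$ for integral $\rho$.
\item The $\Z[\![q]\!]$-span of the $\partial_\alpha\sigma(0)$ is a unital subring for the quantum product $*_{\sigma(0)}$. It reduces to $H_\Z$ modulo $q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $s=0$, $\tau=0$ and $c=0$ in \eqref{eq:pairing}. By Proposition \ref{prop:integral}, the pairing of any two of the derivatives in (2) lies in $\Z[\hbar][\![q]\!]$. Modulo $q$, the Gram matrix of the $\hbar\partial_\alpha I(0)$ is that of the Poincar\'e pairing on $H_\Z$, which is unimodular. This proves (1) and the first half of (2). The second half follows from $P_\rho\,\hbar\partial_\alpha I=\hbar\partial_\rho\,\hbar\partial_\alpha I$ and the Leibniz rule.

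Reduce the isomorphism of Theorem \ref{thm:main} modulo $\hbar$. Then $\hbar\partial_\alpha$ acts as quantum multiplication by $\partial_\alpha\sigma$, and $I$ becomes an element $\upsilon$ which is invertible because $\upsilon\equiv1$ modulo $q$. By (2), at $\tau=0$ the product $\partial_\alpha\sigma*\partial_\gamma\sigma*\upsilon$ is a $\Z[\![q]\!]$-combination of the $\partial_\lambda\sigma*\upsilon$. By Lemma \ref{lem:divisor}, $\partial_0\sigma*\upsilon=\upsilon$. Cancelling $\upsilon$ gives (3).
\end{proof}

\section{Examples}

We first determine the mirror transformation when $c_1=c_1(X)$ is nef.

\begin{theorem}\label{thm:nef}
Suppose that $c_1$ is nef. Then $I(0)=J(\sigma(0))$ and
\[
\sigma(0)=\sum_{\beta\ne0,\ c_1\cdot\beta=0}q^\beta\sigma_\beta ,
\]
where $\sigma_\beta$ is a rational combination of divisors covered by rational curves on which $c_1$ vanishes. If there is no such divisor, in particular if $X$ is Fano, then $I(0)=J(0)$.
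\end{theorem}

\begin{proof}
Let $\beta\ne0$, and let $X_\beta$ be the image of $F_{0,\beta}$ in $X$. The component of $\ev_{\infty*}\Delta_{0,\beta}$ in $H^{2a}(X)$ is $\hbar^{-c_1\cdot\beta-a}$ times the class of a cycle supported on $X_\beta$. A rational curve through a very general point is free and has $c_1$-degree at least two \cite[II.3]{Kol}. Hence $X_\beta\ne X$ when $c_1\cdot\beta\le1$. It follows that
\[
I(0)=1+\hbar^{-1}\sum q^\beta\sigma_\beta+O(\hbar^{-2})
\]
with $\sigma_\beta$ as stated. At $\tau=0$, the element $Q(1)=M_J(\sigma)^{-1}I$ is polynomial in $\hbar$ and of the form $1+O(\hbar^{-1})$, so it is $1$. Thus $I(0)=J(\sigma(0))$, and the coefficient of $\hbar^{-1}$ gives $\sigma(0)$.
\end{proof}

Next let $X=U/\mathbb K$ be a projective toric manifold, where $U\subset\C^l$ is the open set defined by its fan and $\mathbb K$ is a torus. Let $D_1,\dots,D_l$ be the toric divisors, and write $\beta_i=D_i\cdot\beta$.

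\begin{theorem}\label{thm:toric}
For a projective toric manifold,
\[
I(0)=\sum_\beta q^\beta\prod_{i=1}^l
\frac{\prod_{\nu\le0}(D_i+\nu\hbar)}{\prod_{\nu\le\beta_i}(D_i+\nu\hbar)} .
\]
\end{theorem}

\begin{proof}
Let $\QM_\beta$ be the space of tuples of polynomials $z_i=\sum_{\nu=0}^{\beta_i}a_{i\nu}\zeta^\nu$ which lie generically in $U$, modulo $\mathbb K$. It is the toric manifold $L_0^\beta$ of \cite{Iri06}. Let $\QM^\circ_\beta$ be the open part where $\infty$ is not a base point. Since the fan is complete, there is a class $\gamma$ with $\gamma_i\ge\max(L\cdot\beta,-\beta_i)$ for all $i$. Adding a base point of class $\gamma$ at $\infty$ embeds $\QM^\circ_\beta$ in $\QM_{\beta+\gamma}$. The image is open in the zero locus of the section $(z_i|_{\gamma_i\infty})$ of
\[
W=\bigoplus_i\pi_*(L_i|_{\gamma_i\infty}),
\]
where $L_i$ is the universal line bundle of which $z_i$ is a section.

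Let $\mathfrak Q$ be the algebraic stack of quasimaps of class $\beta+\gamma$ from curves $p\colon C\to\PP^1$, in which both bubbles and base points are allowed \cite{CK10}. We exclude nodes over $\infty$. The same construction embeds $G^\circ_{0,\beta}$ in $\mathfrak Q$ as an open part of the zero locus of a section of $W$. The completion $\cD$ along it is an approximation with $G'=G^\circ_{0,\beta}$.

We check that $\cD$ is transversal. Given $v$, a matched pair is a section of the smooth stack over $C$ obtained from $v^*\cV'$ by enlarging $X$ to $[\C^l/\mathbb K]$ away from $Z$. Its tangent complex along the section is a sheaf $\mathcal T$ with an exact sequence
\[
0\to T_X(-Z)\to\mathcal T\to\bigoplus_iL_i|_{\gamma_i\infty}\to0 .
\]
The quotient of $\mathcal T$ by its torsion at $\infty$ contains $T_X(-Z+m\infty)$ for $m=\min\gamma_i$, with cokernel of finite length. So $H^1(\mathcal T)=0$ by Lemma \ref{lem:vanish}(2), and the sequence gives \eqref{eq:trans}. By Proposition \ref{prop:compare}, $\Delta_{0,\beta}=0_W^![\sC_\cD]$.

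There is a contraction $c\colon\mathfrak Q^\main\to\QM_{\beta+\gamma}$. To define it, let $\beta_y$ be the class of the part of the curve beyond a node $y$. The bundle $L_i(\sum_y(D_i\cdot\beta_y)\cC_y)$ has degree zero on the bubbles and descends to $\PP^1$. The section $z_i$ descends away from the attaching points. Its polar parts there are killed by a power of $f$, so they vanish on the main part. The contraction is compatible with $W$, its section and $\ev_\infty$.

Fix a point of $\QM^\circ_\beta$. On a small \'etale neighborhood $S$ of it in $\QM_{\beta+\gamma}$, the base locus splits into an outer part through $\infty$ and a disjoint inner part. Consider the open substack of $\mathfrak Q^\main\times_{\QM_{\beta+\gamma}}S$ where the bubbles are stable and lie over the inner part, and the base points lie over the outer part. It is proper over $S$: limits are given, uniquely, by stable reduction at the inner base points, which is local on $\PP^1$. It maps isomorphically to $S$ over the dense open set without base points. The preimage of $\QM^\circ_\beta$ in it is the base change of $G^\circ_{0,\beta}\cap\mathfrak Q^\main$. Specialization to the normal cone commutes with proper birational push-forward. Hence $c_*[\sC_\cD]$ is the class of the normal bundle of $\QM^\circ_\beta$ in $\QM_{\beta+\gamma}$, and $c_*\Delta_{0,\beta}$ is the Euler class of the excess bundle on $\QM^\circ_\beta$.

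It remains to localize. The fixed locus of $\QM^\circ_\beta$ is the intersection of the $D_i$ with $\beta_i<0$. Along it, the line bundle of the coefficient $a_{i\nu}$ has first Chern class $D_i+(\beta_i-\nu)\hbar$. The normal directions are those with $0\le\nu<\beta_i$, and the excess directions are those with $\beta_i<\nu<0$. Therefore
\[
\ev_{\infty*}\Delta_{0,\beta}
=\frac{\prod_{\beta_i<0}D_i\prod_{\beta_i<\nu<0}(D_i+\nu\hbar)}
{\prod_{\beta_i\ge0}\prod_{0<\nu\le\beta_i}(D_i+\nu\hbar)},
\]
which is the stated coefficient.
\end{proof}

This series is the localization $\Xi(\Delta)$ of Iritani's Floer fundamental cycle \cite[\S4]{Iri06}. Since $H$ is generated by divisors, $FH(X)|_{\tau=0}$ is generated by $I(0)$ under the $P_\rho$. After extension of scalars it is therefore Iritani's equivariant Floer cohomology of $X$. Theorems \ref{thm:main} and \ref{thm:toric} identify that module with the pulled-back quantum $D$-module without using the toric mirror theorem, and they give another proof of the non-equivariant form of that theorem.

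We finish with the Hirzebruch surface $\mathbb F_2$. Let $D_1=D_2$ be the class of a fiber and let $D_4$ be the section of square $-2$. The first Chern class is nef, and the effective classes on which it vanishes are the multiples of $D_4$. For $a\ge1$ the coefficient of $q^{aD_4}$ in $I(0)$ is
\[
\frac{\prod_{-2a<\nu\le0}(D_4+\nu\hbar)}{\prod_{\nu=1}^a(D_1+\nu\hbar)^2},
\]
and so
\[
\sigma(0)=-D_4\sum_{a\ge1}\frac{(2a-1)!}{(a!)^2}\,q^{aD_4}.
\]
The surface $\mathbb F_2$ deforms to $\PP^1\times\PP^1$, for which $\sigma(0)=0$ by Theorem \ref{thm:nef}. Thus the mirror transformation cannot be omitted from Theorem \ref{thm:main}. The Floer fundamental cycle depends on the complex structure, although the cone on which it lies does not.

\end{document}
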